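\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\KM}{K^{\mathrm{M}}}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}

\title[Injectivity in the first unstable degree]{Injectivity in the first unstable degree for the homology of the general and special linear groups of a field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an infinite field and let $g_n$ be the stabilization map $H_n(\GL_{n-1}(F),k)\to H_n(\GL_n(F),k)$. It is known to be injective when $k$ is a field in which $(n-1)!$ is invertible. We prove that $g_n$ is injective for all $n$ when $k=\F_\ell$ and $\ell\geq 5$. If $F$ contains an algebraically closed field, the same holds for $k=\Z[1/6]$. The groups $H_{n+1}(\GL_n(F),\GL_{n-1}(F);\F_\ell)$ are shown to be generated, over Milnor $K$-theory, by those with $n\leq[F(\mu_\ell):F]$. For these coefficients, with $n-1$ invertible, we also find the kernel of $H_n(\SL_{n-1}(F),k)\to H_n(\SL_n(F),k)$.
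\end{abstract}

\maketitle

\section{Introduction}

Once the exact range of homology stability is known for a family of groups, the next task is to describe the first map which is not an isomorphism. For the general linear groups of an infinite field $F$ this map is
\[
g_n:H_n(\GL_{n-1}(F),k)\longrightarrow H_n(\GL_n(F),k),
\]
and Suslin \cite{Su1} proved that its cokernel is $\KM_n(F)\otimes k$. Hutchinson and Tao \cite{HT} found the exact range for the special linear groups in characteristic zero. They showed that the integral cokernel is then the Milnor-Witt group $\KMW_n(F)$ for even $n$, and $2\KM_n(F)$ for odd $n\geq3$. Schlichting \cite{Sch} removed the restriction on the characteristic. None of these theorems describes the kernel.

Suslin asked whether stabilization for $\GL_n(F)$ is injective on rational homology (see \cite[Problem 4.13]{Sah}). For the map $g_n$ this was proved for $n\le 4$ by Mirzaii \cite{Mz} and earlier authors, and for all $n$ by Galatius, Kupers and Randal-Williams \cite{GKR2}. The latter show that $g_n$ is injective whenever $k$ is a field in which $(n-1)!$ is invertible. With coefficients $\F_\ell$, this settles only the finitely many cases $n\leq\ell$.

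The kernel of $g_n$ is a quotient of $H_{n+1}(\GL_n(F),\GL_{n-1}(F);k)$. It is also shown in \cite{GKR2} that for $k=\Q$ these groups form a module over Milnor $K$-theory, whose generators in ranks $n\geq4$ are given by the third Harrison homology of the Milnor ring. This description by itself puts no bound on the ranks of the generators. We obtain such a bound with finite coefficients, and use it to remove the factorial.

\begin{thm}\label{thm:main}
Let $F$ be an infinite field and let $\ell\geq5$ be a prime.
\begin{enumerate}
\item For $k=\F_\ell$, the map $g_n$ is injective for all $n$.
\item If $F$ contains an algebraically closed field and $k=\Z[1/6]$, then $g_n$ is injective for all $n$.
\item The $\KM_\bullet(F)/\ell$-module $\bigoplus_{n\geq1}H_{n+1}(\GL_n(F),\GL_{n-1}(F);\F_\ell)$ is generated by the terms with $n\leq[F(\mu_\ell):F]$.
\item $\Tor_3^{\KM_\bullet(F)/\ell}(\F_\ell,\F_\ell)$ vanishes in degrees $n\geq\ell$.
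\item Let $n\geq2$. Suppose that $k=\F_\ell$ and $\ell\nmid n-1$, or that $F$ is as in (2) and $k=\Z[\frac1{6(n-1)}]$. Then the map
\[
H_n(\SL_{n-1}(F),k)_{F^\times}\longrightarrow H_n(\SL_n(F),k)
\]
is injective. For even $n$ its cokernel is $\KMW_n(F)\otimes k$.
\end{enumerate}
\end{thm}
\begin{proof}
The five parts are, in order, Corollary \ref{cor:inj}, Theorem \ref{thm:int}, Theorem \ref{thm:gen}, Theorem \ref{thm:tor} and Corollary \ref{cor:sl}.
\end{proof}

The starting point is the vanishing line for $E_\infty$-homology in \cite{GKR2}. As in the rational argument given there, it identifies the generators of the relative homology with relations among the Steinberg relations (Section \ref{sec:B}). We have to show that there are no new relations of this kind in high degree.

The first difficulty is to find one degree in which this is true for all fields. We find it at $n=\ell$ (Section \ref{sec:low}). In that rank $(n-1)!$ is still invertible, so relative classes come from absolute ones. On the other hand, by the norm residue theorem, the stable homology in the relevant degrees is generated by classes of rank at most $[F(\mu_\ell):F]<\ell$.

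The second difficulty is to pass from one degree to the next, since comparison with stable homology is no longer available. We use Milnor's filtration of $\KM_\bullet(F(t))$ to show that the next group of syzygies is unchanged on passing from $F$ to $F(t)$. The vanishing of motivic cohomology on semi-local simplices, due to Suslin \cite{Su3} and Levine \cite{Le}, then forces this group to be zero (Section \ref{sec:syz}). The closest earlier results are rational: Rudenko's homotopy invariance theorem for polylogarithmic complexes next to the Milnor degree \cite{Ru}, and Bolbachan's comparison with motivic cohomology \cite{Bo}. The syzygy groups themselves occur in Positselski's Koszulity conjectures \cite{Po}.

The theorem falls short of full integral injectivity in two ways. The primes $2$ and $3$ are not treated; the assumption $\ell\geq5$ is needed in Lemmas \ref{lem:XB}, \ref{lem:bar} and \ref{lem:stable}. Also, (1) does not formally imply an integral statement, and we do not decide whether the extra hypothesis in (2) can be dropped.

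\section{Notation and Background Results}

\emph{Throughout, $F$ is an infinite field, $\ell\geq5$ is a prime and $\F=\F_\ell$.} We put $e=[F(\mu_\ell):F]\leq\ell-1$. Thus $e=1$ if $F$ has characteristic $\ell$.

\subsection{Milnor $K$-theory and motivic cohomology}
Let $R$ be a semi-local ring with infinite residue fields. Put $V(R)=R^\times/\ell$, let $\Lambda(R)$ be the exterior algebra on $V(R)$, and let
\[
A(R)=\KM_\bullet(R)/\ell=\Lambda(R)/J(R).
\]
The ideal $J(R)$ is generated by the elements $x\wedge(1-x)$.

\begin{thm}[Milnor \cite{Mi}]\label{thm:milnor}
The residues at the monic irreducible polynomials $P$ give a split exact sequence
\[
0\to A_n(F)\to A_n(F(t))\xrightarrow{(\partial_P)}\bigoplus_PA_{n-1}(F[t]/P)\to0 .
\]
For $c\in F$, taking leading coefficients at $t=c$ defines a ring homomorphism $s_c:A(F(t))\to A(F)$.
\end{thm}

Here $\partial_P$ kills symbols of units at $P$, and sends $\{P,u_2,\ldots,u_n\}$ to $\{\bar u_2,\ldots,\bar u_n\}$.

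\begin{thm}\label{thm:mot}
Let $R$ be the semi-local ring of a smooth $F$-variety at finitely many points.
\begin{enumerate}
\item $H^i(R,\Z(n))=0$ for $i>n$, and $H^n(R,\Z(n))=\KM_n(R)$ \cite{NS,Ke}.
\item If $\ell\neq\mathrm{char}\,F$, then $H^i(R,\Z/\ell^r(n))\cong H^i_\et(R,\mu_{\ell^r}^{\otimes n})$ for $i\leq n$ \cite{Vo}. If moreover $e=1$, the ring $K_\bullet(F;\Z/\ell)$ is generated by $F^\times$ and the Bott element \cite[VI.4]{We}.
\item If $\ell=\mathrm{char}\,F$, then $H^i(R,\Z/\ell(n))=0$ for $i\neq n$, and $K_\bullet(F;\Z/\ell)=A(F)$ \cite{GL}.
\end{enumerate}
\end{thm}

Let $R_m$ be the semi-local ring of the algebraic simplex $\Delta^m_F$ at its vertices. These rings form a simplicial ring $R_\bullet$. We have $R_0=F$ and $R_1\subset F(t)$, and the two face maps $R_1\to F$ are evaluation at $0$ and $1$.

\begin{thm}[{\cite[\S2]{Su3}, \cite{Le}}]\label{thm:hat}
For $n\geq1$, the total complex of the simplicial complex $m\mapsto\Z(n)(R_m)$ is acyclic.
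\end{thm}

In Levine's formulation this total complex computes the zeroth slice of $\Z(n)$; see also \cite{BF,KS}. The case of an arbitrary field follows from that of a finitely generated one by passing to the limit.

\subsection{Homology of the general linear group}
Until Section \ref{sec:inj}, $k$ denotes either $\F$ or $\Z_{(\ell)}$. Put $H_{n,d}=H_d(\GL_n(F),k)$. We call $n$ the \emph{rank}, $d$ the \emph{degree}, and $d-n$ the \emph{excess}. Block sum of matrices makes $H=\bigoplus H_{n,d}$ a ring, graded-commutative with respect to degree. Stabilization is multiplication by the generator $\sigma\in H_{1,0}$. We identify $H_{1,1}$ with $F^\times\otimes k$.

\begin{thm}[Suslin \cite{Su1}]\label{thm:suslin}
The group $H_d(\GL_n(F),\GL_{n-1}(F);k)$ is zero for $d<n$. For $d=n$ it is $\KM_n(F)\otimes k$, and $a_1\times\cdots\times a_n\in H_{n,n}$ maps to $\{a_1,\ldots,a_n\}$. In particular $\sigma:H_{n-1,d}\to H_{n,d}$ is bijective for $d<n$.
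\end{thm}

It follows that $x\times(1-x)$ is a multiple of $\sigma$. Applying the determinant, we find
\begin{equation}\label{eq:st}
x\times(1-x)=\sigma\cdot\big(x\wedge(1-x)\big)\quad\text{in }H_{2,2},
\end{equation}
where $\wedge$ is the Pontryagin product in $H_\bullet(F^\times,k)$. The determinant also shows that $\sigma$ is injective on $H_{1,d}$. We set
\[
M_n=H_{n+1}(\GL_n(F),\GL_{n-1}(F);k),\qquad C_n=\Ker(g_n),
\]
so that there is an exact sequence
\begin{equation}\label{eq:les}
H_{n,n+1}\to M_n\xrightarrow{\ \partial\ }C_n\to0 .
\end{equation}

\subsection{$E_\infty$-homology}
The complexes $\bR(n)=C_\bullet(B\GL_n(F),k)$ form an $E_\infty$-algebra $\bR$, graded by rank, whose homology ring is $H$. Tensor products of such objects will always be derived.

\begin{thm}[Galatius, Kupers, Randal-Williams \cite{GKR2}]\label{thm:gkr}
With integer coefficients, $H^{E_\infty}_{n,d}(\bR)=0$ for $d<2n-2$. The group $H^{E_\infty}_{n,2n-2}(\bR)$ is $\Z\sigma$ if $n=1$, is $\Z/p$ if $n>1$ is a power of the prime $p$, and is zero otherwise.
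\end{thm}

By \cite[\S11]{GKR1}, an algebra which is $k$ in rank zero has a CW model with no cells below any given vanishing line for its $E_\infty$-homology.

\section{The algebra $\bB$}\label{sec:B}

In this section we realize the relative homology of excess at most one inside the homology of an algebra. This yields a description of the generators of $M=\bigoplus_{n\geq1}M_n$ and of the elements of $C_n$.

\subsection{Definition}
Let $\bS$ be the free $E_\infty$-algebra on $\sigma$, so that $\bS(n)=C_\bullet(B\Sigma_n,k)$. Define
\[
\bB=\bR\otimes_{\bS}k .
\]
The cofibre $\bR/\sigma$ of multiplication by $\sigma$ computes the relative homology of the pairs $(\GL_n(F),\GL_{n-1}(F))$. The algebra map $\bR\to\bB$ factors through a map of $\bR$-modules $\bR/\sigma\to\bB$.

\begin{lem}\label{lem:XB}
The fibre of $\bR/\sigma\to\bB$ has no homology in excess $\leq1$. Hence $H(\bB)$ is zero in negative excess, is the ring $\KM_\bullet(F)\otimes k$ in excess $0$, and is $M$ in excess $1$.
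\end{lem}
\begin{proof}
The fibre is $\bR\otimes_\bS\Phi$, where $\Phi$ is the fibre of $\bS/\sigma\to k$. The mod $\ell$ homology of $\bS$ is free graded-commutative on $\sigma$ and on certain iterated Dyer-Lashof operations applied to $\sigma$ \cite{CLM}. Such a generator has rank $\ell^j$, with $j\geq1$, and degree at least $(2\ell-3)\ell^{j-1}$. Its excess is therefore at least $\ell-3\geq2$. Thus $\Phi(0)\simeq0$ and each $\Phi(r)$ has homology only in excess $\geq2$. By finite generation this holds for both choices of $k$.

Filtering $\Phi$ by rank, we filter $\bR\otimes_\bS\Phi$ with quotients $\bB\otimes_k\Phi(r)$, $r\geq1$. Suppose that $\bB$ has no homology of negative excess in ranks less than $n$. Then the fibre has homology only in excess $\geq2$ in rank $n$. By Theorem \ref{thm:suslin}, $\bB$ has none of negative excess in rank $n$, and the induction continues. The ring structure in excess $0$ is as stated because $H\to H(\bB)$ is a ring homomorphism.
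\end{proof}

This lemma defines the module structure in Theorem \ref{thm:main}(3).

\subsection{The bar construction}

\begin{lem}\label{lem:bar}
In rank $n$, the homology of $k\otimes_\bB k$ vanishes in excess less than $\min(n,4)$.
\end{lem}
\begin{proof}
The $E_\infty$-homology of $\bB$ is that of $\bR$ with the class $\sigma$ removed. Since $6$ is invertible in $k$, Theorem \ref{thm:gkr} gives a CW model of $\bB$ whose cells $(n,d)$ satisfy $d\geq2n-1$ for $n\leq4$, and $d\geq2n-2$ for $n\geq5$.

The algebra $k\otimes_\bB k$ is the suspension of $\bB$ as an augmented $E_\infty$-algebra. It has a cell $(n,d+1)$ for each of these cells, of excess at least $\min(n,4)$. The associated graded of its skeletal filtration is the free $E_\infty$-algebra on its cells. The bound persists there, because $\min(n,4)$ is subadditive and homotopy orbits do not lower connectivity.
\end{proof}

\begin{cor}\label{cor:tor}
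Let $k=\F$ and $A=A(F)$. For $n\geq4$,
\[
\Tor_3^A(\F,\F)_n\cong(M/A_+M)_n .
\]
\end{cor}
\begin{proof}
Consider the bar spectral sequence $E^2_{p,q}=\Tor_p^{H(\bB)}(\F,\F)_q$, where $q$ is the excess. It converges to the homology of $\F\otimes_\bB\F$ in excess $p+q$. By Lemma \ref{lem:XB} it lies in the first quadrant, and
\[
E^2_{3,0}=\Tor^A_3(\F,\F),\qquad E^2_{1,1}=M/A_+M,\qquad E^2_{0,2}=0 .
\]
The kernel and cokernel of $d^2:E^2_{3,0}\to E^2_{1,1}$ therefore survive to $E^\infty$. They vanish in ranks $\geq4$ by Lemma \ref{lem:bar}.
\end{proof}

\subsection{The kernel $C_n$}

\begin{lem}\label{lem:form}
Let $n\geq2$. Every element of $C_n$ has the form
\[
\sum_ic_i\,\alpha_i\times\big(x_i\wedge(1-x_i)\big)\times\gamma_i ,
\]
where $c_i\in k$, the $\alpha_i$ and $\gamma_i$ are words in elements of $F^\times$, and
\[
\sum_ic_i\,\alpha_i\otimes x_i\otimes(1-x_i)\otimes\gamma_i=0\quad\text{in }(F^\times\otimes k)^{\otimes n}.
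\]
\end{lem}
\begin{proof}
Regard $\bB$ as an associative dg algebra, and build a quasi-free model of it by induction on rank. The generators adjoined in rank $n$ form a free complex quasi-isomorphic to the desuspension of $(k\otimes_\bB k)(n)$. By Lemma \ref{lem:bar} we may take them to have excess at least $\min(n,4)-1$. Thus generators of excess $0$ have rank $1$, and those of excess $1$ have rank $1$ or $2$.

Let $T$ be the tensor algebra on the generators of excess $0$. Let $W$ be the part of the model of excess $\leq1$. It is obtained from $T$ by attaching a free bimodule $T\otimes y\otimes T$ for each generator $y$ of excess $1$. Every class in $M$ is represented by a cycle of $W$.

Since $T$ is free on cycles and $H_{1,1}\cong H_{1,1}(\bB)$, the map $T\to\bB$ lifts up to homotopy to an algebra map $T\to\bR$. By Lemma \ref{lem:XB}, the composite $T\to\bR\to\bR/\sigma$ extends to a map of $T$-bimodules $W\to\bR/\sigma$ lifting $W\to\bB$. The connecting map of $\bR/\sigma$ is null on $\bR$, so its composite with $W\to\bR/\sigma$ factors through the free bimodule $W/T$. It sends a generator $y$ of rank $r$ to a class $p_y\in H_{r-1,r}$, and comparison of the two cofibre sequences gives $\sigma p_y=[dy]$, up to a sign independent of $y$.

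If $r=1$, then $p_y=0$ and $dy$ maps to zero in $F^\times\otimes k$. If $r=2$, then $dy$ maps to zero in $\KM_2(F)\otimes k$. Its image in $(F^\times\otimes k)^{\otimes2}$ is then a combination of tensors $x\otimes(1-x)$. By \eqref{eq:st} and the injectivity of $\sigma$ on $H_{1,2}$, the class $p_y$ is the same combination of the classes $x\wedge(1-x)$.

Finally, let $w=\sum\alpha_iy_i\gamma_i$ be a cycle, with $\alpha_i,\gamma_i\in T$. Then
\[
\sum(-1)^{|\alpha_i|}\alpha_i(dy_i)\gamma_i=0\qquad\text{and}\qquad\partial[w]=\pm\sum(-1)^{|\alpha_i|}\alpha_ip_{y_i}\gamma_i ,
\]
which is the assertion.
\end{proof}

The next lemma is a quantitative form of the injectivity theorem of \cite{GKR2}. The elements $p_n$ in its proof are, up to sign, the primitive classes attached to symbols, and the factorial is the one familiar from \cite{Su1}.

\begin{lem}\label{lem:exp}
$(n-1)!\,C_n=0$. In particular $C_n=0$ for $n\leq\ell$.
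\end{lem}
\begin{proof}
We may assume $n\geq2$. For $a\in F^\times$, scalar multiplication $F^\times\times\GL_r(F)\to\GL_r(F)$ gives an operator $D_a:H_{r,d}\to H_{r,d+1}$. The class $a\in H_1(F^\times)$ is primitive, so $D_a$ is an odd derivation of $H$. In rank one it is $a\wedge-$, and in particular $D_a\sigma=a$.

We first calculate formally. Let $\mathcal S$ be the free graded-commutative ring on symbols $z_I$ of degree $|I|$, for $I\subset\{1,\ldots,n\}$, and write $\sigma=z_\emptyset$. Regard the $z_I$ as the basis of an exterior algebra on $n$ letters. Exterior multiplication by the $i$th letter extends to an odd derivation $D_i$ of $\mathcal S$, and these derivations anticommute. Put
\[
p_n=(-1)^{n-1}\sigma^nD_1\cdots D_n\log\sigma\in\mathcal S[\sigma^{-1}],
\]
where $D_i\log\sigma$ means $z_i/\sigma$. This is skew-symmetric in the indices. If $p_{n-1}$ is formed in the same way from the indices $2,\ldots,n$, then
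\[
p_n=(n-1)z_1p_{n-1}-\sigma D_1p_{n-1}.
\]
Hence $p_n=(n-1)!\,z_1\cdots z_n-\sigma\Theta_n$ for a unique skew-symmetric $\Theta_n\in\mathcal S$, and
\[
\Theta_n=(n-1)z_1\Theta_{n-1}+D_1p_{n-1},\qquad p_2=z_1z_2-\sigma z_{12},\qquad\Theta_2=z_{12}.
\]

Given $a_1,\ldots,a_n\in F^\times$, map $\mathcal S$ to $H$ by $z_I\mapsto\bigwedge_{i\in I}a_i\in H_{1,|I|}$. This carries $D_i$ to $D_{a_i}$, and makes $\Theta_n$ a skew-symmetric linear map $(F^\times\otimes k)^{\otimes n}\to H_{n-1,n}$. If $a_{n-1}+a_n=1$, then $p_2$ maps to zero by \eqref{eq:st}, and hence so does each later $p_m$. The recursion for $\Theta_n$, together with skew-symmetry, now gives
\[
\Theta_n\big(\alpha\otimes x\otimes(1-x)\otimes\gamma\big)=(n-1)!\;\alpha\times\big(x\wedge(1-x)\big)\times\gamma .
\]
Apply $\Theta_n$ to the relation in Lemma \ref{lem:form}.
\end{proof}

\section{Decomposability in ranks at most $\ell$}\label{sec:low}

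\emph{In this section $k=\F$.} Let $H'\subset H$ be the subring generated by the classes of rank at most $e$. We show first that $H'$ accounts for the stable homology in low degrees, and then that it accounts for $H_{n,n+1}$ when $n\leq\ell$.

\begin{lem}\label{lem:stable}
For $d\leq\ell+1$, the group $H_d(\GL(F),\F)$ is spanned by products of classes coming from $\GL_e(F)$.
\end{lem}
\begin{proof}
Let $F'=F(\mu_\ell)$. The composite $K(F)\to K(F')\to K(F)$ of extension and restriction of scalars is multiplication by $e$, which is prime to $\ell$. So restriction of scalars induces a surjective ring homomorphism $H_\bullet(\GL(F'),\F)\to H_\bullet(\GL(F),\F)$. It carries $\GL_1(F')$ into $\GL_e(F)$. We may therefore assume $e=1$.

Let $\kappa=\tau_{\geq1}K(F)$, so that $B\GL(F)^+=\Omega^\infty\kappa$. Note that $\ell+1\leq2\ell-4$. The first Steenrod power has degree $2\ell-2$, so $\tau_{\leq2\ell-4}\kappa$ is $\ell$-locally a sum of Eilenberg-MacLane spectra. By Cartan's calculation \cite{Ca}, in degrees $\leq2\ell-4$ the ring $H_\bullet(K(\pi,i),\F)$ is free graded-commutative on $\pi/\ell$ in degree $i$ and the $\ell$-torsion of $\pi$ in degree $i+1$. For $1\leq d\leq\ell+1$, homology suspension therefore identifies the indecomposables of $H_\bullet(\GL(F),\F)$ in degree $d$ with
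\[
H_d(\kappa,\F)\cong K_d(F;\Z/\ell).
\]

Now $\Sigma^\infty_+BF^\times\to K(F)$ is a map of ring spectra. On mod $\ell$ homotopy its image contains the units and, if $\ell\neq\mathrm{char}\,F$, the Bott element. By Theorem \ref{thm:mot} it is surjective. Hence $H_d(F^\times,\F)$ maps onto the indecomposables in this range.
\end{proof}

\begin{thm}\label{thm:low}
For $1\leq n\leq\ell$ we have $H_{n,n+1}\subset H'$.
\end{thm}
\begin{proof}
Consider a product of homogeneous classes of rank at most $e$. If one factor has negative excess, then by Theorem \ref{thm:suslin} the product lies in $\sigma H'$. This is always so if the product has negative excess. If every factor has excess $0$, then by the same theorem the product is congruent modulo $\sigma H'$ to a combination of products of units.

Let $z\in H_{n,n+1}$. By Lemma \ref{lem:stable}, $\sigma^Nz\in H'$ for some $N\geq1$. The observations just made give
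\[
\sigma^Nz=\sigma^{N-1}(u+\sigma z'),
\]
where $z'\in H'$ and $u$ is the image of a tensor in $V(F)^{\otimes(n+1)}$. Multiplication by $\sigma$ is injective on $H_{m,n+1}$ for $m\geq n+1$, so $u=\sigma(z-z')$. The tensor therefore has symbol zero, and lies in the ideal generated by the elements $x\otimes(1-x)$. By \eqref{eq:st}, $u=\sigma z''$ with $z''\in H'$. Thus $z-z'-z''\in C_{n+1}$, and $C_{n+1}\subset H'$ by Lemma \ref{lem:form}.
\end{proof}

\begin{cor}\label{cor:gap}
$(M/A_+M)_n=0$ for $e<n\leq\ell$. In particular $\Tor_3^{A(F)}(\F,\F)_\ell=0$ for every infinite field $F$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:exp} and \eqref{eq:les}, $H_{n,n+1}$ maps onto $M_n$. By Theorem \ref{thm:low}, $H_{n,n+1}$ is spanned by products of at least two classes of positive rank. If such a product is non-zero in $H(\bB)$, then no factor has negative excess. So one factor maps to $M$ and the others map to $A_+$. The last statement follows from Corollary \ref{cor:tor}, since $e<\ell$.
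\end{proof}

\section{Syzygies of the Steinberg relations}\label{sec:syz}

We now extend the vanishing in Corollary \ref{cor:gap} to all higher degrees. The induction concerns all infinite fields at once. It is convenient to work over the exterior algebra, so put
\[
Z_n(R)=\Ker\big(J_2(R)\otimes\Lambda^{n-2}(R)\to\Lambda^n(R)\big),\qquad T_n(F)=\Tor_2^{\Lambda(F)}(A(F),\F)_n .
\]
Thus $T_n(F)=Z_n(F)/Z_{n-1}(F)V(F)$.

\begin{lem}\label{lem:change}
For $n\geq5$, $T_n(F)\cong\Tor_3^{A(F)}(\F,\F)_n$.
\end{lem}
\begin{proof}
Use the change of rings spectral sequence
\[
E^2_{p,q}=\Tor^A_p(\F,\F)\otimes\Tor_q^\Lambda(A,\F)\Longrightarrow\Tor^\Lambda_{p+q}(\F,\F).
\]
The abutment lies in internal degree $p+q$. Since $A$ is quadratic, $E^2_{1,1}$ lies in degree $3$ and $E^2_{2,1}$ in degree $4$. In degrees $\geq5$, the differential $d^3$ is therefore an isomorphism $E^2_{3,0}\to E^2_{0,2}$.
\end{proof}

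\begin{lem}\label{lem:contract}
For $n\geq3$, the difference of the two face maps $Z_n(R_1)\to Z_n(F)$ is surjective.
\end{lem}
\begin{proof}
For a functor $\Psi$ write $\pi_j\Psi$ for the homotopy groups of the simplicial group $\Psi(R_\bullet)$. We have to show that $\pi_0Z_n=0$.

The unit $1+(a-1)t$ of $R_1$ joins $1$ to $a$, so $\pi_0V=0$. Hence $\pi_0\Lambda^j=\pi_0A_j=0$ for $j\geq1$, and $\pi_1V^{\otimes n}=0$ by the K\"unneth formula. The kernel of $V^{\otimes n}\to\Lambda^n$ is the sum of the images of the operators $1+(i,i+1)$, so it has trivial $\pi_0$. Therefore $\pi_1\Lambda^n=0$.

Next let $\Psi=H^{n-1}(-,\Z/\ell(n))$. By Theorem \ref{thm:hat}, the first quadrant spectral sequence $E^2_{p,q}=\pi_pH^{n-q}(-,\Z/\ell(n))$ converges to zero. So $d^2$ embeds $\pi_2A_n$ in $\pi_0\Psi$. We claim that $\pi_0\Psi=0$. In characteristic $\ell$ we have $\Psi(R_\bullet)=0$. Otherwise, if $e=1$, Theorem \ref{thm:mot} gives $\Psi(R_\bullet)\cong A_{n-1}(R_\bullet)$, whose $\pi_0$ vanishes. In general the transfer makes $\Psi(R_\bullet)$ a direct summand of $\Psi(R_\bullet\otimes_FF(\mu_\ell))$, which is the corresponding object for the field $F(\mu_\ell)$. Thus $\pi_2A_n=0$.

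The exact sequence $0\to J_n\to\Lambda^n\to A_n\to0$ now gives $\pi_1J_n=0$. Since $\pi_0(J_2\otimes\Lambda^{n-2})=0$, the exact sequence
\[
0\to Z_n\to J_2\otimes\Lambda^{n-2}\to J_n\to0
\]
gives $\pi_0Z_n=0$.
\end{proof}

\begin{lem}\label{lem:inv}
Let $n\geq5$, and suppose that $T_{n-1}(L)=0$ for every finite extension $L$ of $F$. Then $T_n(F)\to T_n(F(t))$ is surjective.
\end{lem}
\begin{proof}
We omit the second argument $\F$ from all Tor groups. Well-order the monic irreducible polynomials so that those of smaller degree come first. Let $G\subset F(t)^\times$ be generated by $F^\times$ and an initial segment of this ordering. Let $\Lambda_G$ be the exterior algebra on $G/\ell$, and let $A_G$ be its image in $A(F(t))$.

The ring $A_G$ consists exactly of the classes with no residue at the primes outside $G$. To see this, take such a class and let $Q$ be the last prime at which it has a residue. That residue can be removed by subtracting symbols $\{Q,u_2,\ldots,u_j\}\in A_G$, where the $u_i$ are polynomials of degree less than $\deg Q$. This introduces residues only at earlier primes. The process terminates, and by Theorem \ref{thm:milnor} what remains lies in $A(F)$.

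We prove the following statements by transfinite induction on the segment:
\begin{enumerate}
\item[(a)] $\Tor_1^{\Lambda_G}(A_G)$ lies in degrees $\leq3$;
\item[(b)] $T_n(F)\to\Tor_2^{\Lambda_G}(A_G)_n$ is surjective.
\end{enumerate}
Both hold for $G=F^\times$, and both pass to unions. For $G=F(t)^\times$, statement (b) is the lemma.

Suppose that they hold for $G$, and let $P$ be the next prime. Put $G'=G\cdot P^\Z$, $L=F[t]/P$, $\Lambda=\Lambda_G$ and $\Lambda'=\Lambda_{G'}$. Reduction $G\to L^\times$ is onto, since $G$ contains all non-zero polynomials of degree less than $\deg P$. Let $N$ be the kernel of $G/\ell\to V(L)$, and define $I$ and $\mathcal K$ by the exact sequences
\begin{gather}
0\to I\to A_G\to A(L)\to0,\label{eq:I}\\
0\to\mathcal K\to\Lambda'\otimes_\Lambda A_G\to A_{G'}\to0.\label{eq:K}
\end{gather}
The middle term of \eqref{eq:K} is $A_G\oplus(P\otimes A_G)$. For $b\in A_G$, the description by residues shows that $\{P\}b\in A_G$ if and only if $b\in I$. Hence $a+P\otimes b\mapsto b$ is an isomorphism of right $\Lambda$-modules $\mathcal K\to I$, lowering degree by one.

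We have $\Lambda\cong\Lambda(L)\otimes\bigwedge N$, where $N$ acts trivially on $A(L)$. So
\[
\Tor^\Lambda_j(A(L))\cong\bigoplus_i\Tor^{\Lambda(L)}_{j-i}(A(L))\otimes\Gamma^iN ,
\]
with the divided power $\Gamma^iN$ in degree $i$. In particular $\Tor_1^\Lambda(A(L))$ lies in degrees $\leq2$. Since $n-1\geq4$, we also have $\Tor_2^\Lambda(A(L))_{n-1}=T_{n-1}(L)=0$. From \eqref{eq:I} and (a) it follows that $I$ is generated in degrees $\leq2$ and that $\Tor_1^\Lambda(I)_{n-1}=0$. Equivalently,
\[
\Tor_0^\Lambda(\mathcal K)\text{ lies in degrees }\leq3,\qquad\Tor_1^\Lambda(\mathcal K)_n=0 .
\]

The algebra $\Lambda'$ is obtained from $\Lambda$ by adjoining one exterior generator. By the change of rings spectral sequence, $\Tor_1^{\Lambda'}(\mathcal K)_n$ is built from subquotients of $\Tor_1^\Lambda(\mathcal K)_n$ and $\Tor_0^\Lambda(\mathcal K)_{n-1}$. It is therefore zero. Since $\Lambda'$ is free over $\Lambda$, the sequence \eqref{eq:K} gives exact sequences
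\[
\Tor_j^\Lambda(A_G)\to\Tor_j^{\Lambda'}(A_{G'})\to\Tor^{\Lambda'}_{j-1}(\mathcal K).
\]
The cases $j=1$ and $j=2$ give (a) and (b) for $G'$.
\end{proof}

\begin{thm}\label{thm:tor}
For every infinite field $F$ and every $n\geq\ell$, we have $\Tor_3^{A(F)}(\F,\F)_n=0$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:change} we must show that $T_n(F)=0$. For $n=\ell$ this is Corollary \ref{cor:gap}. Let $n>\ell$, and assume the result in degree $n-1$ for all infinite fields.

The specializations $s_0$ and $s_1$ are induced by homomorphisms $F(t)^\times\to F^\times$, and so give maps $T_n(F(t))\to T_n(F)$. Both are left inverse to $T_n(F)\to T_n(F(t))$. That map is surjective by Lemma \ref{lem:inv}, so $s_0=s_1$ on $T_n(F(t))$. On $R_1$, however, $s_0$ and $s_1$ are the two face maps. By Lemma \ref{lem:contract}, $s_0-s_1$ maps onto $T_n(F)$. Hence $T_n(F)=0$.
\end{proof}

\section{Injectivity}\label{sec:inj}

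\begin{thm}\label{thm:gen}
For $k=\F$, the $A(F)$-module $M$ is generated by $M_1,\ldots,M_e$.
\end{thm}
\begin{proof}
The group $(M/A_+M)_n$ vanishes for $e<n\leq\ell$ by Corollary \ref{cor:gap}. It vanishes for $n\geq\ell$ by Corollary \ref{cor:tor} and Theorem \ref{thm:tor}.
\end{proof}

\begin{cor}\label{cor:inj}
For all $n\geq1$ there is an exact sequence
\[
0\to H_n(\GL_{n-1}(F),\F_\ell)\to H_n(\GL_n(F),\F_\ell)\to\KM_n(F)/\ell\to0 .
\]
\end{cor}
\begin{proof}
The image of $H\to H(\bB)$ is a subring. It contains $A(F)$, and by Lemma \ref{lem:exp} it contains $M_n$ for $n\leq\ell$. By Theorem \ref{thm:gen} it contains all of $M$. So $C_n=0$ by \eqref{eq:les}.
\end{proof}

To pass to integral coefficients we need a fact about torsion in Milnor $K$-theory. For $n=2$ it is due to Suslin \cite{Su2}. Given the norm residue theorem, a weight argument proves it in every degree.

\begin{lem}\label{lem:tors}
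Suppose that $F$ contains an algebraically closed field, and that $\zeta\in F$ is a primitive $\ell$th root of unity. If $n\geq2$, $b\in\KM_{n-1}(F)$ and $\{\zeta\}b=0$, then $b\in\ell\KM_{n-1}(F)$.
\end{lem}
\begin{proof}
Let $\tau\in H^0(F,\Z/\ell(1))$ correspond to $\zeta$. The integral Bockstein of $\tau b$ is $\{\zeta\}b=0$. So $\tau b$ is the reduction of a class $x\in H^{n-1}(F,\Z(n))$.

The class $x$ comes from a smooth variety $U$ over the algebraic closure $\overline{F_0}$ of the prime field, and $U$ and $x$ are defined over a finite extension $F_0$ of the prime field. The image $x_\ell$ of $x$ in $H^{n-1}_\et(U,\Z_\ell(n))$ is fixed by $\mathrm{Gal}(\overline{F_0}/F_0)$. The Frobenius weights of $H^{n-1}_\et(U,\Q_\ell(n))$ are at most $2(n-1)-2n<0$ \cite{De}. Hence $x_\ell$ is torsion, and so it is the Bockstein of some $y\in H^{n-2}_\et(U,\mu_{\ell^r}^{\otimes n})$.

The reduction of $x_\ell$ modulo $\ell$ is the obstruction to lifting $y$ to coefficients $\mu_{\ell^{r+1}}^{\otimes n}$. The field $F$ contains all roots of unity, so by Theorem \ref{thm:mot} the restriction of $y$ to $F$ is a twist of a sum of symbols, and does lift. Thus $\tau b=0$ in $H^{n-1}_\et(F,\mu_\ell^{\otimes n})\cong A_{n-1}(F)$.
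\end{proof}

\begin{thm}\label{thm:int}
If $F$ contains an algebraically closed field, then $g_n$ is injective with coefficients $\Z[1/6]$ for all $n$.
\end{thm}
\begin{proof}
It is enough to treat $k=\Z_{(\ell)}$ for each $\ell\geq5$, and $n\geq2$. Let $m\in M_n$, and let $\bar m$ be its reduction modulo $\ell$. Here $e=1$, so by Theorem \ref{thm:gen} we have $\bar m\in H_2(F^\times,\F)\cdot A_{n-1}(F)$. There is an exact sequence
\[
0\to H_2(F^\times,\Z)/\ell\to H_2(F^\times,\F)\to\mu_\ell(F)\to0 .
\]
We can therefore write $\bar m=\bar z+\beta b$, where $z\in H_{n+1}(\GL_n(F),\Z_{(\ell)})$, $b\in\KM_{n-1}(F)$, and $\beta\in H_2(F^\times,\F)$ has Bockstein $\zeta$. In characteristic $\ell$ the second term is absent.

Both $\bar m$ and $\bar z$ are reductions of $\Z_{(\ell)}$-classes. Applying the Bockstein gives $\{\zeta\}b=0$, and hence $\beta b=0$ by Lemma \ref{lem:tors}. Thus $m-z\in\ell M_n$. Since $\partial z=0$, we get $\partial m\in\ell C_n$. So $C_n=\ell C_n$. By Lemma \ref{lem:exp}, $C_n$ is also killed by a power of $\ell$. Hence $C_n=0$.
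\end{proof}

\begin{cor}\label{cor:sl}
Let $n$, $k$ and $F$ be as in Theorem \ref{thm:main}(5). The kernel of $H_n(\SL_{n-1}(F),k)\to H_n(\SL_n(F),k)$ is $\mathcal I\cdot H_n(\SL_{n-1}(F),k)$, where $\mathcal I$ is the augmentation ideal of $\Z[F^\times]$. For even $n$ there is an exact sequence
\[
0\to H_n(\SL_{n-1}(F),k)_{F^\times}\to H_n(\SL_n(F),k)\to\KMW_n(F)\otimes k\to0 .
\]
\end{cor}
\begin{proof}
Put $m=n-1$. For $a\in F^\times$, the element $a^m$ acts trivially on the homology of $\SL_m(F)$, and $a^n$ acts trivially on that of $\SL_n(F)$. So stabilization factors through the coinvariants, as observed in \cite[\S5]{HT}.

The kernel and cokernel of the multiplication map $F^\times\times\SL_m(F)\to\GL_m(F)$ are abelian groups killed by $m$, which is invertible in $k$. Hence
\[
H_n(\GL_m(F),k)\cong H_n(F^\times\times\SL_m(F),k)_{F^\times},
\]
and this contains $H_n(\SL_m(F),k)_{F^\times}$ as a direct summand. By Corollary \ref{cor:inj} or Theorem \ref{thm:int}, the summand injects into $H_n(\GL_n(F),k)$. This injection factors through $H_n(\SL_n(F),k)$, which proves the first assertion.

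For even $n$, the integral homology of the pair $(\SL_n(F),\SL_{n-1}(F))$ vanishes below degree $n$ and equals $\KMW_n(F)$ in degree $n$, and $H_n(\SL_n(F),\Z)$ maps onto the latter group. This is \cite[Theorem 1.1]{HT} in characteristic zero and \cite{Sch} in general. The universal coefficient theorem gives the stated cokernel.
\end{proof}

\end{document}
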